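\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{proposition}[teo]{Proposition}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sel}{{\rm Sel}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\sll}{\mathfrak{sl}_2}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}

\begin{document}
\title{\bf Serre's modularity conjecture over finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every continuous, odd, two-dimensional representation of the absolute Galois group of $\Q$ over a finite commutative ring comes from modular forms. Nothing is assumed about the residual characteristic, the residual image or the ramification. The main step is to lift such a representation to a reduced ring of characteristic $0$, in such a way that all components of the lift are geometric. The Fontaine--Mazur conjecture for $\GL_2$ then applies to each component.
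\end{abstract}

\section{Introduction}

Let $A$ be a finite local commutative ring of residual characteristic $p$, and let $\rho:\Gal(\bar\Q/\Q)\to\GL_2(A)$ be continuous. We call $\rho$ {\it odd} if complex conjugation has trace $0$ and determinant $-1$. We call $\rho$ {\it modular} if there are a reduced local ring $B$, finite and free over $\Z_p$, a surjection $B\to A$, and a lift of $\rho$ to $\GL_2(B)$ whose specialization along each homomorphism $B\to\bar\Q_p$ is a Tate twist of the representation attached to a newform. This is a condition on $\rho$ itself, and not only on its trace.

A modular representation is odd. We will prove the converse: {\bf every odd $\rho$ is modular} (Theorem \ref{main}). The prime $p$ may be $2$, and the residual representation may be reducible, non-semisimple or trivial. It follows that the traces of $\rho$ are given by a homomorphism from a weight $2$ Hecke algebra to $A$, and that $\rho$ is a subquotient of the torsion of some $J_1(N)$. In general one newform is not enough (see section 8).

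When $A$ is a field and $\rho$ is irreducible, this is the qualitative form of Serre's conjecture [Se]. It was proved by Dieulefait for odd $p$ and odd level [Di], and in general by Khare and Wintenberger [KW], using [Ki3]. Recent work such as [DP] changes the base field. Here we keep $\Q$, enlarge the coefficients and drop irreducibility. The closest earlier results are the following.
\begin{itemize}
\item For $A$ a field and $\rho$ reducible the question was raised by Wiles. After Hamblen and Ramakrishna [HR], Fakhruddin, Khare and Patrikis [FKP2] answered it for $p\geq3$, except when $\rho$ is a twist of an extension of $1$ by the inverse of the cyclotomic character.
\item For $A$ a quotient of a discrete valuation ring, modular lifts were constructed in [KR] and [CP] for $p\geq5$, under hypotheses on the residual image and on the local behaviour. See [CKW] for the various notions of modularity modulo $p^n$.
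\item For general $A$, theorems identifying a deformation ring with a $p$-adic Hecke algebra give the modularity of the trace, under hypotheses on the residual representation (for instance [Bo], [Em], [De]). The pro-modularity theorem of [OA2] has no residual hypothesis, but it concerns irreducible $2$-adic representations in characteristic $0$.
\end{itemize}

We do not give a new proof of the Khare--Wintenberger theorem. It is used, through the Fontaine--Mazur conjecture, at the very end (see section 3 for the exact status of this input). What we prove is a lifting theorem, and its proof does not involve modular forms.

The lift is built by Ramakrishna's method [Ra] of allowing Steinberg ramification at auxiliary primes. We borrow the idea of playing several such primes against each other from Khare, Larsen and Ramakrishna [KLR], the passage from an approximate lift to an exact one from [FKP1], and the ``shrinking" argument from Shafarevich's work on solvable groups, as presented by Schmidt and Wingberg in [NSW], chapter IX.

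The difficulty is that these primes need not detect the cohomology classes coming from the image of the representation. For $p=2$ such classes arise from derivations of the coefficient ring, however large the image is. We deal with them by changing the coefficient ring as we go. After adjoining $p$-power roots, every such class of the new congruence group becomes almost trivial on the old one. By shrinking, we can then make the image fill the new group without changing the obstruction.

\section{Preliminary results}

We write $G=\Gal(\bar\Q/\Q)$, $c$ for a complex conjugation, $\varepsilon$ for the $p$-adic cyclotomic character, $G_v$ for a decomposition group, and $G_T$ for the Galois group of the maximal extension unramified outside $T$. In $G_q$, $\sigma_q$ is an arithmetic Frobenius and $\tau_q$ a generator of tame inertia. When a new prime is introduced we are free to choose $G_q$ and $\sigma_q$. The upper and lower unipotent matrices with entry $\xi$ are $u(\xi)$ and $u^-(\xi)$, and $\SL_2(R,I)$ is the kernel of $\SL_2(R)\to\SL_2(R/I)$.

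We fix an odd $\rho$ over a local ring $A$ with residue field $\F$, and $a$ with $p^aA=0$.

\medskip
$\bullet$ Orders and local lifts:
\medskip

An {\it order} is a reduced local ring $B$, finite and free over $\Z_p$, with a surjection $B\to A$. Its kernel is denoted by $J$. The {\it components} of a representation over $B$ are its images in the fields that are factors of $B[1/p]$.

If $\alpha\in1+J$, then $B[s]/(s^{p^n}-\alpha)$, with $s\mapsto1$, is an order containing $B$. Since $1+J$ is a finitely generated $\Z_p$-module, for any given integer $\kappa$ we can {\it enlarge} $B$ to an order $B'$ so that all of $1+J$ consists of $\kappa$-th powers of elements of $1+J'$.

Let $S_0$ consist of $p$, $\infty$ and the primes where $\rho$ ramifies.

\begin{lemma}\label{local}
There are an order $B$, a character $\psi:G_{S_0}\to B^\times$ lifting $\det\rho$, and lifts $r_v:G_v\to\GL_2(B)$ of $\rho|_{G_v}$ with determinant $\psi$, for $v\in S_0$, such that every component of $r_v$ is crystalline with distinct Hodge--Tate weights if $v=p$, is odd if $v=\infty$, and satisfies $H^2(G_v,{\rm ad})=0$ otherwise.
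\end{lemma}

\begin{proof}
Let $R_v$ be the universal framed deformation ring of the residual representation of $G_v$ over $W=W(\F)$. For $v=\infty$ we impose trace $0$ and determinant $-1$, and get a completion of $W[X,Y,Z]/(X^2+YZ-1)$.

Each $R_v$ is reduced and $W$-flat, and the points of the required kind are Zariski dense in its generic fibre. For $v=\infty$ this is clear. For $v=p$ it is proved in [BIP1] and [BIP2]. For the other $v$, the ring is reduced and flat of relative dimension $4$ ([Sh], Theorem 2.5, or [DHKM]), and the required points are the regular points of the generic fibre.

Suppose that $R$ is a reduced, flat, complete Noetherian local $W$-algebra with a local homomorphism to $A$. The ideals of $R$ defined by a dense set of closed points of $R[1/p]$ have zero intersection. By compactness, finitely many of them have intersection inside the kernel of $R\to A$. So $R\to A$ factors through a reduced finite flat quotient, all of whose components belong to the given set.

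Apply this to each $R_v$ with $v\neq p$, and to a power series ring over $W$ surjecting onto $A$. The tensor product over $W$ of the resulting quotients is an order $B_1$. Put $R=R_p\otimes_WB_1$. By the Kronecker--Weber theorem there is a unique $\psi:G_{S_0}\to R^\times$ that agrees with the determinants of the local lifts on the inertia groups at the finite $v\in S_0$. It lifts $\det\rho$.

If $p$ is odd then $\psi(c)=-1$. If $p=2$ we replace $R$ by
$$R/(\psi(c)+1)=R_2\otimes_{W[\{\pm1\}]}B_1,$$
where $-1\in\Q_2^\times$ acts on $R_2$ through the universal determinant. This ring is $W$-flat, because $R_2$ is flat over the deformation ring of the determinant [BIP1], hence over $W[\{\pm1\}]$. Its generic fibre is open and closed in the previous one.

In both cases the compactness argument, applied to the crystalline points of $R$, gives an order $B$. For finite $v$, the character $\psi/\det r_v$ is unramified with values in $1+J$. Enlarge $B$ and twist $r_v$ by an unramified square root of it with values in $1+J$.
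\end{proof}

Choose $P_1,P_2,P_3\in\SL_2(\Z)$ such that the matrices $P_iE_{12}P_i^{-1}$ form a basis of $\sll(\Z)$. Choose three primes $v_i\notin S_0$ with $\rho(\sigma_{v_i})=1$ and $v_i\equiv1\pmod{p^a}$. After enlarging $B$ we have unramified lifts
$$r_{v_i}(\sigma_{v_i})=\beta_iP_i\,\diag(v_i,1)P_i^{-1},\qquad\beta_i\in1+J,\qquad\beta_i^2v_i=\psi(\sigma_{v_i}).$$
Put $S=S_0\cup\{v_1,v_2,v_3\}$ and $H=\ker\varepsilon\cap\ker\psi$. The inertia groups at primes outside $S$ lie in $H$.

\medskip
$\bullet$ Good representations:
\medskip

Let $\BB$ be $B$ or a power series ring over $B$. It maps to $A$, with the variables going to $0$. For $q\notin S_0$, a representation $G_q\to\GL_2(\BB)$ is {\it of Steinberg type} if it is tame, has determinant $\psi$, and is conjugate to one of the form
$$\sigma_q\mapsto\beta\,\diag(q,1),\qquad\tau_q\mapsto u(\xi).$$
We allow $\xi=0$.

Let $R$ be a finite quotient of $\BB$ through which $\BB\to A$ factors. A {\it good representation} over $R$ consists of a finite set $T\supset S$, a lift $\varrho:G_T\to\GL_2(R)$ of $\rho$ with determinant $\psi$, and lifts $\varrho_v:G_v\to\GL_2(\BB)$ of $\varrho|_{G_v}$ for $v\in T$, such that:
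\begin{itemize}
\item[-] for $v\in S$, $\varrho_v=C_vr_vC_v^{-1}$ with $C_v\equiv1$ modulo the maximal ideal;
\item[-] for $v\in T\setminus S$, $\varrho_v$ is of Steinberg type.
\end{itemize}
The matrices $N_i=(C_{v_i}P_i)E_{12}(C_{v_i}P_i)^{-1}$ are then a basis of $\sll(\BB)$.

\begin{lemma}\label{start}
Given $m\geq1$, we can enlarge $B$ so that there are an element $x\in J$, with $x^b=p^a$ for some $b$, and a good representation over $B/x^m$.
\end{lemma}

\begin{proof}
Choose $l$ with $J^l\subset p^aJ$, and $b>lm$. Let $B'$ be the subring of the reduced ring $B[1/p][x]/(x^b-p^a)$ generated by $B$, $x$ and $x^{-m}J$. The new generators are topologically nilpotent, so $B'$ is local and finite over $\Z_p$. We have $B'=B+J'$, where $J'$ is the sum of the $J^ix^{j-im}$ with $i,j\geq0$ not both zero.

The ambient ring is graded by $\Z/b$, and the degree $0$ part of $J'$ is the sum of the $J^ip^{as}$ with $j-im=bs$. These lie in $J$: this is clear if $s\geq0$, and if $s<0$ then $i\geq l|s|$. Hence $B'/J'=A$, and $B'$ is an order.

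Since $J\subset x^mB'$, the map $B\to B'/x^m$ factors through $A$. So $\rho\otimes_AB'/x^m$, with the lifts $r_v$, is good.
\end{proof}

We apply this once and for all with $m=108$. The element $x$ is not a zero divisor in any order containing $B$.

\medskip
$\bullet$ Obstructions:
\medskip

Let $\varrho$ be good over $R$, and let $\tilde R\to R$ be a map of finite quotients of $\BB$ whose kernel $D$ has square zero. Put $M=\sll\otimes D$, choose $e\geq1$ with $p^eM=0$, and let $M^*={\rm Hom}(M,\mu_{p^e})$. Take a continuous set-theoretic lift $\tilde\varrho$ of $\varrho$ to $\tilde R$ with determinant $\psi$. The cochains
\begin{equation}\label{cochain}
\tilde\varrho(g)\tilde\varrho(h)\tilde\varrho(gh)^{-1}-1,\qquad\tilde\varrho(g)\varrho_v(g)^{-1}-1\quad(v\in T)
\end{equation}
define a class in $H^2_c(G_T,M)$, the cohomology of the mapping fibre of the map $C^\bullet(G_T,M)\to\bigoplus_{v\in T}C^\bullet(G_v,M)$. By Poitou--Tate duality ([Ne], chapter 5), cup product followed by ${\rm inv}:H^3_c(G_T,\mu_{p^e})\to\Z/p^e$ identifies this group with the dual of $H^1(G_T,M^*)$. We therefore view the class as a linear form
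$$o:H^1(G_T,M^*)\to\Z/p^e,$$
the {\it obstruction}. It has the following standard properties.
\begin{itemize}
\item[-] It vanishes if and only if $\varrho$ lifts to $\tilde R$, with determinant $\psi$, so as to be $(1+M)$-conjugate to $\varrho_v$ at each $v\in T$. Such a lift is good, after conjugating the $\varrho_v$.
\item[-] Changing the local lifts to $\tilde R$ by cocycles $z_v$ changes $o(\phi)$ by the sum of the local pairings $\pm\langle z_v,\phi\rangle_v$.
\item[-] Adding to $T$ a prime with an unramified local lift does not change $o$ on $H^1(G_T,M^*)$.
\end{itemize}

\section{The modularity theorem in characteristic $0$}

\begin{teo}\label{FM}
Let $r:G\to\GL_2(\bar\Q_p)$ be continuous, irreducible, odd, unramified outside a finite set, and de Rham at $p$ with distinct Hodge--Tate weights. Then $r$ is a Tate twist of the representation attached to a newform of weight at least $2$.
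\end{teo}

For $p\geq5$ this combines [KW] with [SW], [Ki2], [Em], [HT] and [Pa]. For $p=3$ it was completed in [Tu1] and in the preprint [Zh]. For $p=2$ it is proved in [Tu2] when the residual image is non-solvable, and in general in the preprint [OA1]; see also [Th]. We use Theorem \ref{FM} only in the proof of Theorem \ref{main}.

\subsection{Road map}

We start from the good representation over $B/x^{108}$ and increase the exponent.

In section 4 we show that Steinberg primes remove the obstruction, provided that it vanishes on the classes coming from the image. In section 5 we show how to make the image as large as possible while keeping the values of the obstruction on those classes. In section 6 we combine this with an enlargement of $B$ to pass from $x^m$ to $x^{m+1}$. After finitely many steps $B$ no longer needs to be enlarged, and in the limit we get a lift over $B$, ramified at infinitely many primes. In section 7 we approximate its components by finitely ramified representations.

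\section{Adding ramification: cycles of auxiliary primes}

We keep the notation $\varrho$, $\tilde R$, $D$, $M$, $e$ of section 2. Put $\nu=p^{e+1}$ and fix a primitive $\nu$-th root of unity $\zeta$. Let $K$ be the field cut out by $\mu_\nu$ and by $\varrho$ modulo the annihilator of $D$. At a prime of $K$ not above $p$ we normalize $\tau$ so that it multiplies the $\nu$-th root of a uniformizer by $\zeta$. Put
$$g_i=\sigma_{v_i}^w,\qquad w=\nu\cdot|\GL_2(R/{\rm Ann}\,D)\times(\Z/\nu)^\times|.$$
Then $g_i$ is a $\nu$-th power in $G_K$.

Let $\Delta$ be the image of $(\varepsilon,\psi)$ modulo $p^f$, where $f>e+1$ is so large that $p^{f-2}\tilde R=0$ and $p^f\nmid\varepsilon(g_i)-1$. Let $\Gamma$ be the image of $G$ in $\GL_2(R)\times\Delta$. It acts on $M^*$.

Suppose that $q\notin T$, and that $\sigma_q$ and $g_i$ have the same image in $\Gamma$. Then $q$ splits completely in $K$, and
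\begin{equation}\label{val}
\ord_p(q-1)=\ord_p(v_i^w-1).
\end{equation}
Moreover, for each $X\in DN_i$ there is a lift $\varrho_q$ of $\varrho|_{G_q}$ of Steinberg type with
\begin{equation}\label{aux}
\varrho_q(\sigma_q)=\varrho_{v_i}(g_i),\qquad\varrho_q(\tau_q)=1+X\qquad\text{in }\GL_2(\tilde R).
\end{equation}
Indeed, $\psi(\sigma_q)/q$ has a square root congruent to $\beta_i^w$ modulo $p^{f-1}$. All the primes added in this section are of this kind.

\begin{lemma}\label{errors}
Suppose that $o$ vanishes on $H^1(\Gamma,M^*)$. Then there are a finite set $Q$ of such primes, lifts $\varrho_q$ as in (\ref{aux}) with $X=X_q$, and a lift $\tilde\varrho:G_{T\cup Q}\to\GL_2(\tilde R)$ of $\varrho$ which is good except that, for $q\in Q$,
$$\tilde\varrho(\tau_q)=1+X_q,\qquad\tilde\varrho(\sigma_q)=(1+s_q)\varrho_q(\sigma_q),\qquad s_q\in M.$$
\end{lemma}

We call $\tilde\varrho$ a {\it lift with errors} $s_q$.

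\begin{proof}
Consider the linear forms $\phi\mapsto\langle X,\phi(\sigma)\rangle$ on $H^1(G_T,M^*)$, where $X\in DN_i$ and $\sigma$ has the same image as $g_i$ in $\Gamma$. The groups $DN_i$ generate $M$. So a class killed by all these forms vanishes on the kernel of $G\to\Gamma$, and is killed by $o$. Hence $o$ is a sum of such forms.

By Chebotarev's theorem we may replace the elements $\sigma$ by Frobenius elements at distinct primes $q$. With the lifts (\ref{aux}) and suitable signs, the obstruction for $T\cup Q$ vanishes on the classes unramified at $Q$. By local duality it is then cancelled by changing the local lifts at $Q$ by unramified cocycles.
\end{proof}

The next lemma will remove the errors. It is a variant of the construction of cohomology classes in [NSW], chapter IX, and of the two-prime argument of [KLR].

\begin{lemma}\label{cycle}
Let $\Omega\supset K$ be a finite Galois extension of $\Q$, unramified outside a finite set $T'\ni p,\infty$. Let $Q\subset T'$ consist of primes split completely in $K$, and let $a_q$ be integers such that $\prod_{q\in Q}\tau_q^{a_q}$ is trivial in $\Gal(\Omega/K)^{\rm ab}$. Let $g$ be a $\nu$-th power in $G_K$, and $X\in M$.

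Then there are a non-empty finite set $Q'$ disjoint from $T'$ and a class $h\in H^1(G_{T'\cup Q'},M)$ such that:
\begin{itemize}
\item[-] $h$ is trivial at the places of $T'\setminus Q$;
\item[-] for $q\in Q$, $h(\tau_q)=0$ and $h(\sigma_q)=a_qX$;
\item[-] for $q\in Q'$, $\sigma_q=g$ on $\Omega$, $h(\tau_q)=X$ and $h(\sigma_q)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify $\mu_\nu$ with $\Z/\nu$ by $\zeta$. At a prime of $K$ not above $p$, the local pairing of two characters $\chi,\eta$ with values in $\Z/\nu$ is, up to a universal sign, $\chi(\sigma)\eta(\tau)$ if $\chi$ is unramified and $-\chi(\tau)\eta(\sigma)$ if $\eta$ is unramified.

{\it Step 1: characters ramified at one prime.} Let $K'/K$ be the maximal abelian extension of exponent $\nu$ unramified outside $T'$. Both $g$ and $\prod\tau_q^{a_q}$ are trivial on $K'\cap\Omega$. So there is a set $\mathcal P$ of positive density of degree one primes $\pp$ of $K$, not above $T'$, whose Frobenius is $g$ on $\Omega$ and $\prod\tau_q^{a_q}$ on $K'$.

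For $\pp\in\mathcal P$, Poitou--Tate duality gives a character $\chi_\pp:G_K\to\Z/\nu$ that is ramified only at $\pp$, has $\chi_\pp(\tau_\pp)=1$, has $\chi_\pp(\sigma_q)=a_q$ at the chosen prime above each $q\in Q$, and is trivial at all other places above $T'$.

{\it Step 2: reciprocity.} Let $\Lambda=(\Z/\nu)[\Gal(K/\Q)]$, with the involution $\gamma^*=\varepsilon(\gamma)\gamma^{-1}$. For $\pp,\pp'\in\mathcal P$ that are equal or lie above distinct rational primes, put
$$\ell(\pp,\pp')=\sum_\gamma\chi_\pp(\sigma_{\gamma^{-1}\pp'})\,\gamma\in\Lambda,$$
omitting $\gamma=1$ if $\pp=\pp'$. The character $y\mapsto\chi_{\pp'}(\gamma^{-1}y\gamma)$ is ramified only at $\gamma\pp'$, where it sends $\tau$ to $\varepsilon(\gamma)^{-1}$. The reciprocity law for its cup product with $\chi_\pp$ reads
$$\chi_{\pp'}(\sigma_{\gamma^{-1}\pp})=\varepsilon(\gamma)^{-1}\chi_\pp(\sigma_{\gamma\pp'}).$$
In other words, $\ell(\pp',\pp)=\ell(\pp,\pp')^*$.

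{\it Step 3: the element $s=\ell(\pp,\pp)$ is of the form $y+y^*$ modulo $p^e$.} Since $s=s^*$, this is clear for odd $p$. For $p=2$ we only have to show that $s_\gamma$ is a multiple of $1+\varepsilon(\gamma)$ modulo $2^e$ when $\gamma$ has order $2$. If $\varepsilon(\gamma)\equiv3\pmod4$, the relation $s_\gamma=\varepsilon(\gamma)s_\gamma$ gives $s_\gamma\equiv0\pmod{2^e}$.

If $\varepsilon(\gamma)\equiv1\pmod4$ we must show that $s_\gamma$ is even. Let $F$ be the fixed field of $\gamma$, and let $K(\sqrt\alpha)$ be the field cut out by $\chi_\pp$ modulo $2$. Compare the quadratic forms ${\rm Tr}_{K/F}(\alpha z^2)$ and ${\rm Tr}_{K/F}(z^2)$ over $F$. They are isometric at the places above $T'\setminus Q$, where $\alpha$ is a local square. The other places are odd and unramified in $K$, and there both forms are isometric to unimodular ones, except at the place below $\pp$. At that place they are $\langle\alpha_\pp,\alpha_{\gamma\pp}\rangle$ and $\langle1,1\rangle$.

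By the product formula for Hasse invariants, the Hilbert symbol $(\alpha_\pp,\alpha_{\gamma\pp})$ is trivial. The valuation of $\alpha_\pp$ is odd and that of $\alpha_{\gamma\pp}$ is even. Hence $\alpha_{\gamma\pp}$ is a square, and $s_\gamma$ is even.

{\it Step 4: the cycle.} The map $\ell(\pp,\cdot)$ is the Frobenius map of an extension of $K$ with group $\Lambda$. For $\pp$ above distinct rational primes these extensions are independent, as their ramification shows. So the primes avoiding one given value of each of $n$ such maps have density $(1-1/|\Lambda|)^n$. It follows that, if $\mathcal X\subset\mathcal P$ has positive upper density, then for all but finitely many $\pp$ every fibre of $\ell(\pp,\cdot)$ on $\mathcal X$ has positive upper density.

Take a subset of $\mathcal P$ of positive upper density on which $\ell(\pp,\pp)$ has a constant value $s\equiv y+y^*$. By the last remark we can choose in it, one after the other, primes $\pp_0,\dots,\pp_\nu$ above distinct rational primes, with any prescribed values of $\ell(\pp_i,\pp_j)$ for $i<j$. With indices modulo $\nu+1$, we arrange that $\ell(\pp_i,\pp_{i+1})=-y$, and that $\ell(\pp_i,\pp_j)=0$ for distinct non-adjacent $i,j$. Then for each $j$,
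$$\sum_i\ell(\pp_i,\pp_j)=s-y-y^*\equiv0\pmod{p^e}.$$

Let $\chi=\sum_i\chi_{\pp_i}$, and let $h$ be the corestriction of $\chi X$ from $K$ to $\Q$. For $z\in G_K$ we have $h(z)=\sum_\gamma\chi(\gamma^{-1}z\gamma)\gamma X$. The first two properties hold because $\nu+1\equiv1\pmod\nu$. For the third, choose $\sigma_{\pp_j}$ in the kernel of $\chi_{\pp_j}$. Then $h(\tau_{\pp_j})=X$ and $h(\sigma_{\pp_j})=\sum_i\ell(\pp_i,\pp_j)X=0$.
\end{proof}

\begin{lemma}\label{correct}
Let $\tilde\varrho$ be a lift with errors, and let $\Omega$ be the field cut out by $\tilde\varrho$ and $\Delta$. Suppose that either
\begin{itemize}
\item[(a)] $\tau_q$ is trivial in $\Gal(\Omega/K)^{\rm ab}$ for each $q\in Q$, or
\item[(b)] $pM=0$ and $\sum_qX_q\otimes s_q=0$ in $M\otimes_{\F_p}M$.
\end{itemize}
Then $\varrho$ has a good lift to $\tilde R$ for which the image of $H$ contains $1+M$. Its local lifts at $T$ are conjugates of the $\varrho_v$.
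\end{lemma}

\begin{proof}
Choose additive generators $Y_j$ of $M$, each lying in some $DN_{i(j)}$. In case (b) take them to be a basis. Write $-s_q=\sum_ja_{qj}Y_j$. In both cases $\prod_q\tau_q^{a_{qj}}$ is trivial in $\Gal(\Omega/K)^{\rm ab}$ for each $j$.

For each $j$ in turn, apply Lemma \ref{cycle} with $X=Y_j$, $g=g_{i(j)}$ and $T'$ the set of all places used so far, and replace $\tilde\varrho$ by $(1+h)\tilde\varrho$. Each time we enlarge $\Omega$ by the field cut out by $h|_{G_K}$. That field is abelian over $K$ and unramified at $Q$, so the hypothesis on the $a_{qj}$ persists.

At the end the errors are zero. At the new primes the lift has the form (\ref{aux}), and inertia supplies the elements $1+Y_j$ of the image of $H$.
\end{proof}

\section{Enlarging the image}

A map from $\{0,1\}^N$ to an abelian group has {\it degree at most $\delta$} if it has the form $\lambda\mapsto\sum_{|I|\leq\delta}\lambda^Ia_I$, where $\lambda^I=\prod_{i\in I}\lambda_i$. The next lemma is a well-known form of the Chevalley--Warning theorem.

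\begin{lemma}\label{CW}
Let $Y$, $Y'$ be finite abelian $p$-groups, and let $F:\{0,1\}^N\to Y$ have degree at most $\delta$.
\begin{itemize}
\item[(i)] For any map $\theta:Y\to Y'$, the degree of $\theta\circ F$ is bounded in terms of $\delta$, $Y$ and $Y'$.
\item[(ii)] If $N$ is large in terms of $\delta$ and $Y$, then $F(\lambda)=F(0)$ for some $\lambda\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $\theta$ extends linearly to the group ring $(\Z/|Y'|)[Y]$. In that ring $[F(\lambda)]=\prod_I\big(1+\lambda^I([a_I]-1)\big)$, and the augmentation ideal is nilpotent. This gives (i).

For (ii), let $\theta:Y\to\F_p$ be the indicator function of $F(0)$. If $N$ exceeds the degree of $\theta\circ F$, then $\sum_\lambda(-1)^{\lambda_1+\dots+\lambda_N}\theta(F(\lambda))=0$. So $\lambda=0$ is not the only non-zero term.
\end{proof}

\begin{lemma}\label{shrink}
Fix $\tilde R\to R$, $\Delta$, a subgroup $\Gamma\subset\GL_2(R)\times\Delta$ and $\delta$. Let $N$ be large in terms of these data. Let $\varrho^\lambda$, for $\lambda\in\{0,1\}^N$, be good representations over $R$ with the same set $T$, all giving maps $G\to\Gamma$. Suppose that, for each $g$, the matrices $\varrho^\lambda(g)\in M_2(R)$ and $\varrho^\lambda_v(g)\in M_2(\tilde R)$ have degree at most $\delta$ in $\lambda$.

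Then for some $\lambda\neq0$ we have $o^\lambda(\phi)=o^0(\phi)$ for all $\phi\in H^1(\Gamma,M^*)$. Here $\phi$ is pulled back to $G_T$ by $\varrho^\lambda$ and $\varrho^0$ respectively.
\end{lemma}

\begin{proof}
Fix a cocycle representing each $\phi$. Fix also a rule that lifts matrices from $R$ to $\tilde R$ with any prescribed lift of the determinant, and use it to form (\ref{cochain}). The cup product of (\ref{cochain}) with $\phi$ is a compactly supported $3$-cocycle with values in $\mu_{p^e}$.

Each value of this cocycle depends on $\lambda$ only through at most three of the matrices in the statement. By Lemma \ref{CW}(i), the cocycle has degree bounded independently of $N$ and $T$. Since inv is additive, the same is true of $\lambda\mapsto(o^\lambda(\phi))_\phi$. Now apply Lemma \ref{CW}(ii).
\end{proof}

Let $\BB_r=B[[t_1,\dots,t_r]]$, with maximal ideal $\mathfrak n$. For a fixed $m$ put
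$$R_{r,j}=\BB_r/\big(x^m,(t)\mathfrak n^j\big),\qquad(t)=(t_1,\dots,t_r).$$

\begin{proposition}\label{generic}
Let $\varrho$ be good over $B/x^m$. For all $r$ and $j$, it has a good lift to $R_{r,j}$ for which the image of $H$ contains $\SL_2(R_{r,j},(t))$.
\end{proposition}

\begin{proof}
We use induction on $j$, for all $r$ at once. The case $j=0$ is trivial. The kernel of $R_{r,j+1}\to R_{r,j}$ is killed by $\mathfrak n$, so we may take $e=1$, and the field $K$ does not depend on $r$.

For $\lambda\in\{0,1\}^N$ define $\BB_{rN}\to\BB_r$ by $t_{i,l}\mapsto\lambda_lt_i$. These maps take good representations to good representations, with entries of degree at most $j+1$ in $\lambda$ over $R_{r,j+1}$. If $\lambda\neq0$ they are surjective, and they preserve the condition on the image of $H$.

Specialize in this way the representation over $R_{rN,j}$ given by induction. For $\lambda\neq0$, the image $\Gamma$ in $\GL_2(R_{r,j})\times\Delta$ is the product of $\SL_2(R_{r,j},(t))$ and the image of $\varrho$. It does not depend on $N$ or $\lambda$. For $\lambda=0$ we get $\varrho$ itself, and $o^0=0$ because $B/x^m$ is a subring of $R_{r,j+1}$. By Lemmas \ref{shrink} and \ref{errors}, for $N$ large some specialization with $\lambda\neq0$ has a lift with errors to $R_{r,j+1}$.

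This holds for every $r$. Apply it with $rN$ in place of $r$, and specialize again. The element $\sum_qX_q\otimes s_q$ of the specialized lift has degree at most $2j+2$ in $\lambda$, and it vanishes at $\lambda=0$. By Lemma \ref{CW}(ii), for $N$ large it vanishes at some $\lambda\neq0$. Lemma \ref{correct}(b) completes the induction.
\end{proof}

\section{Lifting to characteristic $0$}

A good representation over $B/x^m$ is called {\it full} if the image of $H$ contains $\SL_2(B/x^m,J)$.

\subsection{Gaining one power of $x$}

\begin{lemma}\label{step}
Let $n=d+1$ and $m\geq4n$. Let $\varrho$ be good and full over $B/x^m$, and let $o$ be its obstruction for $B/x^{m+n}\to B/x^m$, so that $M\cong\sll(B/x^n)$. Suppose that $o(x^d\phi)=0$ for all $\phi\in H^1(\Gamma,M^*)$. Then $\varrho$ modulo $x^{m-d}$ has a good and full lift to $B/x^{m+1}$.
\end{lemma}

\begin{proof}
The module attached to $B/x^{m+1}\to B/x^{m-d}$ is again $M$. By (\ref{cochain}), the obstruction for this map is $\phi\mapsto o(x^d\phi)$. So Lemma \ref{errors} gives a lift with errors. It suffices to check hypothesis (a) of Lemma \ref{correct}.

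The commutator of $\diag(1+y,(1+y)^{-1})$ and $u(\xi)$ is $u(y(2+y)\xi)$. The values of $y(2+y)$ at $y=x^n$ and $y=x^{n+1}$ generate an ideal containing $x^{2n+1}$. Since $m-d\geq3n+1$, each $1+X_q$ is therefore a product of commutators of elements of $\SL_2(B/x^{m+1},x^n)$.

By fullness, these elements are images of elements of $H\cap G_K$, up to factors in $1+M$. Such factors commute with matrices congruent to $1$ modulo $x^n$, so they do not affect the commutators. Hence $\tau_q$ is a product of commutators in $\Gal(\Omega/K)$.
\end{proof}

\subsection{Adjoining roots}

\begin{lemma}\label{roots}
Let $m\geq n$, and let $\kappa$ be a power of $p$ killing $B/x^n$. Let $B'\supset B$ be an order such that every element of $1+xB$ is a $2\kappa$-th power in $1+J'$. Let $M=\sll(B'/x^n)$, and let $\Gamma\subset\GL_2(B'/x^m)\times\Delta$ contain $\SL_2(B'/x^m,J')\times1$. Let $\Gamma_0\subset\Gamma$ consist of the elements whose matrix comes from $\GL_2(B)$.

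Then $x^{26}\phi$ restricts to zero on $\Gamma_0$, for every $\phi\in H^1(\Gamma,M^*)$.
\end{lemma}

\begin{proof}
We view $\phi$ as a cocycle, and evaluate it on $\SL_2(B',J')$. As a module for this group, $M^*$ is $M_2(D')$ modulo scalars, where $D'$ is the dual of $B'/x^n$. Write $(w_+,w_0,w_-)$ for the class of $\left(\begin{smallmatrix}w_0&w_+\\w_-&0\end{smallmatrix}\right)$. The matrix $\diag(t,t^{-1})$ multiplies the three coordinates by $t^2$, $1$, $t^{-2}$, and
\begin{equation}\label{action}
u(\xi)(w_+,w_0,w_-)=(w_+-\xi w_0-\xi^2w_-,\;w_0+2\xi w_-,\;w_-).
\end{equation}

{\it The torus.} Let $\mathcal T$ be the group of $\kappa$-th powers of diagonal matrices in $\SL_2(B',J')$. Each $\alpha\in1+xB$ occurs both as $t$ and as $t^2$ for elements $\diag(t,t^{-1})$ of $\mathcal T$. On diagonal matrices the middle coordinate of $\phi$ is a homomorphism, so it vanishes on $\mathcal T$.

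For commuting elements we have $(\gamma_0-1)\phi(\gamma)=(\gamma-1)\phi(\gamma_0)$. Taking $\gamma_0\in\mathcal T$ with $t^2=1+x$, we see that $x\phi$ is a coboundary on $\mathcal T$. So, after multiplying $\phi$ by $x$ and subtracting a coboundary, we may assume that $\phi$ vanishes on $\mathcal T$. Then $\phi$ is $\mathcal T$-equivariant.

{\it The unipotent subgroups.} Write $\phi(u(\xi))=(f_+(\xi),f_0(\xi),f_-(\xi))$ for $\xi\in xB$. For $\alpha\in1+xB$, equivariance gives
$$f_+(\alpha\xi)=\alpha f_+(\xi),\qquad f_0(\alpha\xi)=f_0(\xi),\qquad f_-(\alpha\xi)=\alpha^{-1}f_-(\xi).$$
By (\ref{action}), $f_-$ is additive. So $f_-(y\xi)=\mu(y)f_-(\xi)$ for $y\in xB$, where $\mu(y)=-y/(1+y)$. Therefore $f_-$ is killed by $\mu(x)^2-\mu(x^2)$ and by $\mu(x)^3-\mu(x^3)$. These are unit multiples of $2x^2$ and $3x^4$. After multiplying $\phi$ by $x^4$ we have $f_-=0$.

Now $f_0$ is additive, so it vanishes on $x^2B$. Then $f_+$ is additive on $x^2B$, and $f_+(yx^2)=yf_+(x^2)$ for $y\in xB$. The same reasoning applies to $u^-$. After multiplying $\phi$ by $x^2$, there are thus $w,w'\in D'$ with
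$$\phi(u(\xi))=(\xi w,0,0),\qquad\phi(u^-(\xi))=(0,0,\xi w')\qquad(\xi\in x^3B).$$
Adding the coboundary of $(0,w,0)$, we may assume that $w=0$. Apply $\phi$ to the identity
$$u(\xi)u^-(\xi)=u^-(\xi/t)\,\diag(t,t^{-1})\,u(\xi/t),\qquad\xi=x^3,\quad t=1+\xi^2.$$
The first coordinate gives $x^9w'=0$.

{\it Conclusion.} The cocycle now vanishes on $\mathcal T$, $u(x^9B)$ and $u^-(x^9B)$, hence on $\SL_2(B,x^9)$. The image of that group is normal in $\Gamma_0$, so it fixes the values of $\phi$ on $\Gamma_0$. By (\ref{action}) and its analogue for $u^-$, with $\xi=x^9$ and $\xi=x^{10}$, such fixed vectors are killed by $x^{19}$. Altogether we have multiplied by $x^{1+4+2+19}$.
\end{proof}

\subsection{An infinitely ramified lift}

\begin{proposition}\label{infinite}
After enlarging $B$, there is a continuous lift $\rho_\infty:G\to\GL_2(B)$ of $\rho$ with determinant $\psi$ such that:
\begin{itemize}
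\item[-] $\rho_\infty(H)\supset\SL_2(B,J)$;
\item[-] $\rho_\infty|_{G_v}$ is conjugate to $r_v$ for $v\in S$;
\item[-] at the ramified primes $q\notin S$ it is of Steinberg type, and $\ord_p(q-1)$ is bounded.
\end{itemize}
\end{proposition}

\begin{proof}
{\it First phase.} Let $\varrho$ be good over $B/x^m$, with $m\geq108$. We construct a good and full representation over $B'/x^{m+1}$, for some order $B'\supset B$.

Take $d=26$, $n=27$, and $B'$ as in Lemma \ref{roots}. Let $y_1,\dots,y_r$ generate $J'$. Apply Proposition \ref{generic} to $\varrho\otimes B'$, with $rN$ variables and with $j$ so large that the $j$-th power of the maximal ideal of $B'$ lies in $x^mB'$. Specializing by $t_{i,l}\mapsto\lambda_ly_i$ gives good representations $\varrho^\lambda$ over $B'/x^m$. Their entries, and those of their local lifts modulo $x^{m+n}$, have degree bounded independently of $N$.

For $\lambda\neq0$ the representation $\varrho^\lambda$ is full. Its image $\Gamma$ is the product of $\SL_2(B'/x^m,J')$ and the image of $\varrho$, so it does not depend on $N$ or $\lambda$. For $\lambda=0$ we get $\varrho$, whose image lies in $\Gamma_0$. By Lemmas \ref{shrink} and \ref{roots}, for $N$ large there is $\lambda\neq0$ with
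$$o^\lambda(x^{26}\phi)=o^0(x^{26}\phi)=0\qquad\text{for all }\phi\in H^1(\Gamma,M^*).$$
Lemma \ref{step} now applies to $\varrho^\lambda$.

{\it Second phase.} Since $x^b=p^a$, we can choose $d$ such that $v_1^2-1$ divides $x^d$. Put $n=d+1$. By Lemma \ref{start} and finitely many applications of the first phase, we have an order $B$ and a good and full $\varrho$ over $B/x^m$ with $m\geq4n$. From now on $B$ is fixed.

The matrix $\varrho(\sigma_{v_1}^2)$ is a scalar times an element of $\SL_2(B/x^m,J)$. By fullness there is $z\in\sigma_{v_1}^2H$ with $\varrho(z)$ scalar. The image of $z$ is central in $\Gamma$, and it acts on $M^*$ as $v_1^2$. Hence $v_1^2-1$ kills $H^1(\Gamma,M^*)$, and Lemma \ref{step} applies.

Repeating this, we get good and full representations modulo $x^m$ for all large $m$, each congruent to the next modulo $x^{m-d}$. Let $\rho_\infty$ be their limit. A local lift, once introduced, is only ever changed by conjugation, so $\rho_\infty$ has the stated local shape. The exponent $w$ of section 4 is the same at all steps of the second phase, so (\ref{val}) bounds $\ord_p(q-1)$.
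\end{proof}

\section{Proof of the main theorem}

The next argument is a version of the relative deformation theory of [FKP1]. We give it in full, since we need it for every $p$.

\begin{proposition}\label{finite}
Let $r:G\to\GL_2(\OO)$ be a component of $\rho_\infty$, where $\OO$ is the ring of integers of a $p$-adic field. Modulo any given power of $p$, $r$ is congruent to a representation $r':G\to\GL_2(\OO)$ that is odd, unramified outside a finite set, and crystalline at $p$ with distinct Hodge--Tate weights.
\end{proposition}

\begin{proof}
Put $V=\sll(\OO)$ and $V_k=V/p^k$. The letter $C$ denotes constants that depend only on $r$. We take $k$ large in terms of these constants, and then $N$ arbitrarily large in terms of $k$.

We consider finite sets $T$ containing $S$ and the primes where $r$ modulo $p^N$ ramifies. Each $v\in T$ comes with a representation $r'_v$ over $\OO$ congruent to $r|_{G_v}$ modulo $p^N$. At first $T$ is minimal and $r'_v=r|_{G_v}$. Later we add primes $q\equiv v_1\pmod{p^N}$ with $r'_q$ of Steinberg type.

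{\it Step 1: local conditions.} For each $v$ we choose a family $\Phi_v(y)$ of representations of $G_v$ with determinant $\psi$, given by power series over $\OO$, with $\Phi_v(0)=r'_v$:
\begin{itemize}
\item[-] for $v=\infty$, a family of conjugates, of dimension $2$;
\item[-] for $v=p$, a small polydisc in the space of crystalline lifts with the given weights and determinant, which is smooth of dimension $4$ ([Ki1], Theorem 3.3.8);
\item[-] for the other $v\in S_0$, a small polydisc in the space of all lifts with determinant $\psi$, which is smooth of dimension $3$ at $r'_v$;
\item[-] for $v\notin S_0$, where $r'_v$ is of Steinberg type, the family obtained by replacing $\xi$ by $\xi+y_3$ and conjugating by $u^-(y_1)u(y_2)$.
\end{itemize}
Let $Z_v\subset Z^1(G_v,V)$ be the saturation of the module of tangent cocycles of $\Phi_v$ at $0$. It contains the coboundaries, and in the four cases its rank is $2$, $4$, $3$, $3$.

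In the last case the tangent cocycle in the direction $y$ sends $\sigma_v$ to $(1-v^{-1})y_1E_{21}+(1-v)y_2E_{12}$, and $\tau_v$ to $y_3E_{12}$ plus $y_1$ times an integral matrix. So $(v-1)Z_v$ consists of tangent cocycles. Hence there is one constant $c_0$ such that $p^{c_0}Z_v$ consists of tangent cocycles for all $v$. Taylor's formula now gives the following. If $y\equiv0\pmod{p^{c_0+k}}$, $j\geq2c_0+k$ and $z\in Z_v$, there is $y'\equiv y\pmod{p^{j-c_0}}$ with
\begin{equation}\label{taylor}
\Phi_v(y')\equiv(1+p^jz)\Phi_v(y)\pmod{p^{j+k}}.
\end{equation}

For $j\leq k$, let $L_v$ be the image of $Z_v$ in $H^1(G_v,V_j)$. Let $\Sel_j\subset H^1(G_T,V_j)$ and $\Sel_j^*\subset H^1(G_T,V_j^*)$ be the corresponding Selmer and dual Selmer groups.

{\it Step 2: comparison of the Selmer groups.} The image $\Gamma_\infty$ of $(r,\varepsilon)$ is a compact $p$-adic Lie group, and it has a normal subgroup that is open in $\SL_2(\OO)$. By [La] and Whitehead's lemma, $H^0$ and $H^1$ of $\Gamma_\infty$ with values in $V[1/p]$ or its Tate dual vanish, and the cohomology of lattices is finitely generated. So $H^0$ and $H^1$ of $\Gamma_\infty$ with values in $V_j$ or $V_j^*$ have order at most $p^C$.

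Since $Z_v$ is saturated, $Z_v/p^j$ embeds in $Z^1(G_v,V_j)$. Therefore
$$|L_v|/|H^0(G_v,V_j)|=|\OO/p^j|^{{\rm rank}\,Z_v-3}.$$
The product of these numbers over $T$ is $1$. By the Greenberg--Wiles formula, the ratio $|\Sel_j|/|\Sel_j^*|$ lies between $p^{-C}$ and $p^C$.

Saturation also shows that the local conditions on $V_j\cong p^{k-j}V_k$ are the inverse images of those on $V_k$. With the bounds on $H^0$, we get
$$|\Sel_k[p^j]|\leq p^C|\Sel_j|,\qquad|\Sel_j^*|\leq p^C|\Sel_k^*[p^j]|.$$
It follows that
\begin{equation}\label{compare}
|p^j\Sel_k|\geq p^{-C}|p^j\Sel_k^*|.
\end{equation}

{\it Step 3: we can choose $T$ so that $p^{k-1}\Sel_k^*=0$.} Suppose that $\phi\in\Sel_k^*$ and $p^{k-1}\phi\neq0$. By (\ref{compare}) there is $h\in\Sel_k$ with $p^{k-C}h\neq0$. We will add one prime to $T$ and decrease $|\Sel_k^*|$.

Work in a basis where $r(\sigma_{v_1})$ is a scalar times $\diag(v_1,1)$. Let $f_1(g)\in\OO/p^k$ be the upper left entry of $h(g)$, and let $f_2(g)\in\OO/p^k$ be the $\OO$-linear pairing of $\phi(g)$ with $E_{12}$. Let $G'$ be the kernel of $G\to\Gamma_\infty$.

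By Step 2, the restrictions of $h$ and $\phi$ to $G'$ are not killed by $p^{k-C}$. Their images are $G$-stable, and the image of $\OO[G]$ in ${\rm End}_\OO(V)$ is open. So the homomorphisms $f_i|_{G'}$ are not killed by $p^{k-C}$ either, for a larger $C$. After increasing $C$ once more, the kernel of each $p^{k-C}f_i|_{G'}$ has index greater than $2$, and two cosets of these kernels cannot cover $G'$. Hence there is $g\in G'\sigma_{v_1}$ with $p^{k-C}f_i(g)\neq0$ for $i=1,2$.

Choose $q\notin T$ with $\sigma_q$ sufficiently close to $g$. Take $r'_q$ unramified, of Steinberg type, and diagonal on $\sigma_q$. Let $\Sigma$ be the intersection of the dual Selmer groups for $T$ and $T\cup\{q\}$.

The cocycle $\sigma_q\mapsto0$, $\tau_q\mapsto E_{12}$ lies in $Z_q$, and its pairing with $\phi$ is a unit times $f_2(g)$. So $\Sigma$ has index at least $|\OO/p^{k-C}|$ in the old group.

A class of the new group defines a linear form on the unramified classes at $q$, and lies in $\Sigma$ when this form is zero. The form kills the cocycles whose value at $\sigma_q$ has zero diagonal, because they lie in $Z_q$. It also kills $\OO h$, by reciprocity. So $\Sigma$ has index at most $|\OO/p^C|$ in the new group. As $k>2C$, the order has decreased.

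{\it Step 4: successive approximation.} Let $n\geq N$. Suppose that $r_n$ is a representation of $G_T$ modulo $p^n$ with determinant $\psi$, congruent to $r$ modulo $p^{N-k}$, and equal on each $G_v$, $v\in T$, to some $\Phi_v(y_v)$ with $y_v\equiv0\pmod{p^{c_0+k}}$. For $n=N$ we can take $r$ and $y_v=0$.

Let $o$ be the obstruction to lifting $r_n$ modulo $p^{n+k}$ with these local lifts. As in Lemma \ref{step}, the obstruction for passing from $p^{n-k+1}$ to $p^{n+1}$ is $p^{k-1}o$. It vanishes on $\Sel_k^*$, so it is cancelled by changing the local lifts by elements of the $Z_v$. By (\ref{taylor}), and because $Z_v$ contains the coboundaries, we get $r_{n+1}$ with the same properties, congruent to $r_n$ modulo $p^{n-k+1}$.

The $r_n$ and the $y_v$ converge. The limit $r'$ is unramified outside $T$, and it belongs to the families $\Phi_p$ and $\Phi_\infty$.
\end{proof}

We can now state the theorem, with two consequences. Let $\T(N)$ be the ring generated by the operators $T_\ell$ and $\langle\ell\rangle$, for $\ell\nmid N$, on cusp forms of weight $2$ for $\Gamma_1(N)$.

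\begin{teo}\label{main}
Let $A$ be a finite commutative ring, and let $\rho:\Gal(\bar\Q/\Q)\to\GL_2(A)$ be continuous and odd.
\begin{itemize}
\item[(i)] If $A$ is local, of any residual characteristic $p$, then $\rho$ is modular. The newforms can be taken of weight at least $2$ and of level prime to $p$.
\item[(ii)] For some $N$ there is a ring homomorphism $\T(N)\to A$ that sends $T_\ell$ to $\tr\,\rho(\sigma_\ell)$ and $\ell\langle\ell\rangle$ to $\det\rho(\sigma_\ell)$, for all $\ell\nmid N$.
\item[(iii)] For some $N$, the Galois module $A^2$ is a subquotient of the torsion of $J_1(N)$.
\end{itemize}
\end{teo}

\begin{proof}
(i) Let $\prod\OO_i$ be the normalization of the order $B$ of Proposition \ref{infinite}, and take $n$ with $p^n\prod\OO_i\subset J$. By Proposition \ref{finite}, approximate each component of $\rho_\infty$ modulo $p^n$ by some $r'_i$. Then $(r'_i)_i$ takes values in $\GL_2(B)$ and lifts $\rho$.

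The components of $\rho_\infty$ are absolutely irreducible, so the $r'_i$ are too if $n$ is large. Theorem \ref{FM} applies to each of them. The levels are prime to $p$ because the $r'_i$ are crystalline.

For (ii) and (iii) we may assume that $A$ is local, since $N$ can be replaced by a multiple. Let $N_0$ be a common multiple of the levels in (i).

(ii) Put $\T=\varprojlim_s\T(N_0p^s)\otimes\Z_p$. The eigenvalues of a newform of any weight at least $2$ and of level dividing $N_0$ define a continuous homomorphism on $\T$ ([Hi], section 1). Twisting by Dirichlet characters of $p$-power conductor gives a continuous map $\T\to\T[[\Z_p^\times]]$ with $T_\ell\mapsto[\ell]T_\ell$ and $\langle\ell\rangle\mapsto[\ell]^2\langle\ell\rangle$. So the same is true of Tate twists.

We obtain a continuous map $\T\to\prod\OO_i$. Its image lies in $B$, because the images of the generators do. The composite $\T\to A$ factors through a finite level.

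(iii) Let $\mathfrak a_s\subset\Z_p[[G]]$ be the annihilator of the Tate module $U_s$ of $J_1(N_0p^s)$. If $y\in\bigcap\mathfrak a_s$, then the $\T$-valued trace vanishes on $yg$ for all $g\in G$. By the proof of (ii), so does the trace of each $r'_i$. As $r'_i$ is absolutely irreducible, $r'_i(y)=0$. Hence $y$ kills $A^2$.

By compactness some $\mathfrak a_s$ kills $A^2$. Since $\Z_p[[G]]/\mathfrak a_s$ embeds in a power of $U_s$, the module $A^2$ is a subquotient of the torsion of a power of $J_1(N_0p^s)$. By the theory of oldforms, that power is an isogeny factor of some $J_1(N)$.
\end{proof}

\section{Final remarks}

\subsection{Coefficients in a field}

If $A$ is a field, each component of $B$ has residual representation $\rho$. Modulo $p$, a Tate twist is a twist by a Dirichlet character. So every odd $\rho:G\to\GL_2(\bar\F_p)$ is the reduction of a stable lattice in the representation of a single newform. This includes the cases left out of [FKP2]. The proof gives no bound for the level.

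\subsection{Several newforms are needed}

In Theorem \ref{main}(i) one cannot require $B$ to be a domain. By level raising [Ri], take two newforms with the same irreducible residual representation, one unramified and one Steinberg at a prime $\ell\neq p$. Glue their representations over $B_0=\OO\times_\F\OO$. For $n$ large, both
$$\ell\,\tr(\sigma_\ell)^2-(\ell+1)^2\det(\sigma_\ell)\qquad\text{and}\qquad\tau_\ell^{\ell^2-1}-1$$
are non-zero over $A=B_0/p^n$.

A lift to an order that is a domain is tame at $\ell$, and $\tau_\ell^{\ell^2-1}$ acts unipotently on it. If this action is non-trivial, the eigenvalues of $\sigma_\ell$ have ratio $\ell$. So one of the two expressions vanishes on any such lift, and none exists.

\section{Bibliography}
\small
\setlength{\parindent}{0pt}

[Bo] B\"ockle, G., {\it On the density of modular points in universal deformation spaces}, Amer. J. Math. {\bf 123} (2001)

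[BIP1] B\"ockle, G., Iyengar, A., Pa\v sk\=unas, V., {\it On local Galois deformation rings}, Forum Math. Pi {\bf 11} (2023)

[BIP2] B\"ockle, G., Iyengar, A., Pa\v sk\=unas, V., {\it Zariski density of crystalline points}, Proc. Natl. Acad. Sci. USA {\bf 120} (2023)

[CP] Camporino, M., Pacetti, A., {\it Congruences between modular forms modulo prime powers}, Rev. Mat. Iberoam. {\bf 34} (2018)

[CKW] Chen, I., Kiming, I., Wiese, G., {\it On modular Galois representations modulo prime powers}, Int. J. Number Theory {\bf 9} (2013)

[DHKM] Dat, J.-F., Helm, D., Kurinczuk, R., Moss, G., {\it Moduli of Langlands parameters}, J. Eur. Math. Soc. {\bf 27} (2025)

[De] Deo, S., {\it On density of modular points in pseudo-deformation rings}, Int. Math. Res. Not. (2023)

[Di] Dieulefait, L., {\it Remarks on Serre's modularity conjecture}, Manuscripta Math. {\bf 139} (2012); arXiv:math/0603439

[DP] Dieulefait, L., Pacetti, A., {\it Serre's conjectures for $\Q(\sqrt{13})$}, arXiv:2610.38884

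[Em] Emerton, M., {\it Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint (2011)

[FKP1] Fakhruddin, N., Khare, C., Patrikis, S., {\it Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. {\bf 170} (2021)

[FKP2] Fakhruddin, N., Khare, C., Patrikis, S., {\it Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. {\bf 228} (2022)

[HR] Hamblen, S., Ramakrishna, R., {\it Deformations of certain reducible Galois representations, II}, Amer. J. Math. {\bf 130} (2008)

[Hi] Hida, H., {\it Galois representations into $\GL_2(\Z_p[[X]])$ attached to ordinary cusp forms}, Invent. Math. {\bf 85} (1986)

[HT] Hu, Y., Tan, F., {\it The Breuil--M\'ezard conjecture for non-scalar split residual representations}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 48} (2015)

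[KLR] Khare, C., Larsen, M., Ramakrishna, R., {\it Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. {\bf 127} (2005)

[KR] Khare, C., Ramakrishna, R., {\it Lifting torsion Galois representations}, Forum Math. Sigma {\bf 3} (2015)

[KW] Khare, C., Wintenberger, J.-P., {\it Serre's modularity conjecture (I), (II)}, Invent. Math. {\bf 178} (2009)

[Ki1] Kisin, M., {\it Potentially semi-stable deformation rings}, J. Amer. Math. Soc. {\bf 21} (2008)

[Ki2] Kisin, M., {\it The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. {\bf 22} (2009)

[Ki3] Kisin, M., {\it Modularity of $2$-adic Barsotti--Tate representations}, Invent. Math. {\bf 178} (2009)

[La] Lazard, M., {\it Groupes analytiques $p$-adiques}, Publ. Math. IHES {\bf 26} (1965)

[Ne] Nekov\'a\v r, J., {\it Selmer complexes}, Ast\'erisque {\bf 310} (2006)

[NSW] Neukirch, J., Schmidt, A., Wingberg, K., {\it Cohomology of number fields}, 2nd ed., Springer (2008)

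[OA1] OpenAI, {\it Fontaine--Mazur modularity at the prime $2$}, preprint (2026), github.com/openai/math

[OA2] OpenAI, {\it Unrestricted pro-modularity at the prime two}, preprint (2026), github.com/openai/math

[Pa] Pan, L., {\it The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. {\bf 35} (2022)

[Ra] Ramakrishna, R., {\it Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. {\bf 156} (2002)

[Ri] Ribet, K., {\it Raising the levels of modular representations}, Progr. Math. {\bf 81} (1990)

[Se] Serre, J.-P., {\it Sur les repr\'esentations modulaires de degr\'e $2$ de $\Gal(\bar\Q/\Q)$}, Duke Math. J. {\bf 54} (1987)

[Sh] Shotton, J., {\it The Breuil--M\'ezard conjecture when $l\neq p$}, Duke Math. J. {\bf 167} (2018)

[SW] Skinner, C., Wiles, A., {\it Residually reducible representations and modular forms}, Publ. Math. IHES {\bf 89} (1999)

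[Th] Thorne, J., {\it Towards the Fontaine--Mazur conjecture for $\GL_2$}, arXiv:2608.07186

[Tu1] Tung, S.-N., {\it On the automorphy of $2$-dimensional potentially semistable deformations of $G_{\Q_p}$}, Algebra Number Theory {\bf 15} (2021)

[Tu2] Tung, S.-N., {\it On the modularity of $2$-adic potentially semi-stable deformations}, Math. Z. {\bf 298} (2021)

[Zh] Zhang, X., {\it On the Fontaine--Mazur conjecture for $p=3$}, preprint

\end{document}
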